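\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\dbs}{\overline{\partial}^{*}}
\newcommand{\nb}{\overline{\nabla}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Diederich--Forn\ae ss index and boundaries of finite smoothness]{Diederich--Forn\ae ss index and Sobolev regularity in the $\overline{\partial}$--Neumann problem: the sharp range for boundaries of finite smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Consider a bounded pseudoconvex domain in $\C^{n}$ with $C^{k,\alpha}$ boundary, $k\geq 1$, $0<\alpha\leq 1$. We prove that if its Diederich--Forn\ae ss index is $1$, then the Bergman projections and the $\db$--Neumann operators at all form levels are continuous on $W^{s}$ for $0\leq s<k+\alpha-1/2$, and also at the endpoint when $\alpha=1$. Nothing is assumed about the Levi eigenvalues, and the range is best possible for every $k$ and $\alpha$. When the index is $\eta<1$, the same conclusion holds under the additional restriction $s<\eta/(2(1-\eta))$.
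\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Consider a bounded pseudoconvex domain $\Omega\subset\C^{n}$, $n\geq 2$, and write $\delta$ for the distance to $b\Omega$. For some $\eta\in(0,1)$, there is a plurisubharmonic function on $\Omega$, near $b\Omega$, that is comparable to $-\delta^{\eta}$. This is due to Diederich and Forn\ae ss when the boundary is $C^{2}$ (\cite{DF77}), and to Harrington when it is Lipschitz (\cite{Har08}). We call the supremum $DF(\Omega)$ of these $\eta$ the Diederich--Forn\ae ss index. It is the weak index of \cite{Har22}. It is at least as large as the index defined through smooth defining functions, so a lower bound on it is the weaker hypothesis. It equals one on convex domains and on domains with a plurisubharmonic defining function.

\smallskip

On domains with $C^{\infty}$ boundary, a defining function that is plurisubharmonic at the boundary makes the Bergman projections $P_{q}$ and the $\db$--Neumann operators $N_{q}$ continuous on all Sobolev spaces $W^{s}$, $s\geq 0$ (\cite{BS91}). Regularity under index one, together with various side conditions, was obtained in \cite{Kohn99, Har11, PZ14, Liu22}. The closest predecessor of the present paper is the theorem of Liu and Straube (\cite{LS}): if $b\Omega$ is $C^{\infty}$, the index is one, and the $q_{0}$--sums of the Levi eigenvalues are comparable, then $P_{q-1}$ and $N_{q}$ are continuous on all $W^{s}$ for $q\geq q_{0}$. The conjecture that index one alone suffices is recorded in \cite{GS25}.

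Results that connect the index with regularity on nonsmooth domains stop at $s=1/2$. Berndtsson and Charpentier obtained the range $s<DF(\Omega)/2$ on Lipschitz domains (\cite{BC00}), and Michel and Shaw reached $s=1/2$ when there is a plurisubharmonic Lipschitz defining function (\cite{MS01}). For the weighted theory under finite smoothness, see \cite{Har09}.

\smallskip

We remove both the eigenvalue condition and the $C^{\infty}$ hypothesis from the theorem of Liu and Straube, and we determine exactly how much regularity index one gives in each H\"older class of boundaries. For an integer $k\geq 1$ and $0<\alpha\leq 1$, put
\[
r=k+\alpha,\qquad I_{r}=\begin{cases}[0,\,r-\frac12) & \text{if }\alpha<1,\\[2pt] [0,\,r-\frac12] & \text{if }\alpha=1.\end{cases}
\]

\begin{theorem}\label{main}
Let $\Omega\subset\C^{n}$ be a bounded pseudoconvex domain with $C^{k,\alpha}$ boundary. Suppose that
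\begin{equation}\label{range}
s\in I_{r}\qquad\text{and}\qquad 2s\,(1-DF(\Omega))<DF(\Omega).
\end{equation}
Then $P_{q}$, $0\leq q\leq n$, and $N_{q}$, $\db N_{q}$, $\dbs N_{q}$, $1\leq q\leq n$, are continuous in the norm of $W^{s}(\Omega)$. In particular, if $DF(\Omega)=1$, they are continuous for all $s\in I_{r}$.
\end{theorem}

Not a single exponent can be added to $I_{r}$.

\begin{theorem}\label{sharp}
Let $n\geq 2$, $k\geq 1$, and $0<\alpha\leq 1$.

(a) There is a bounded $C^{k,\alpha}$ domain $\Omega\subset\C^{n}$, with a defining function that is plurisubharmonic on $\Omega$, and $f\in C^{\infty}_{0}(\Omega)$, such that $P_{0}f\notin W^{s}$ for every positive $s\notin I_{r}$.

(b) If $r\geq 2$, there is a bounded strictly convex $C^{k,\alpha}$ domain in $\C^{n}$ on which, for $1\leq q\leq n-1$ and every positive $s\notin I_{r}$, neither $P_{q}$ nor $N_{q}$ maps $C^{\infty}_{(0,q)}(\overline{\Omega})$ into $W^{s}$.
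\end{theorem}

Two special cases of Theorem \ref{main} deserve mention. The first is optimal by Theorem \ref{sharp}(b). The second, obtained by letting $k\to\infty$, is the conjecture mentioned above.

\begin{corollary}
On a bounded pseudoconvex $C^{1,1}$ domain of index one, for instance a convex one, all $P_{q}$ and $N_{q}$ are continuous on $W^{s}$ for $0\leq s\leq 3/2$.
\end{corollary}

\begin{corollary}
On a bounded pseudoconvex $C^{\infty}$ domain of index one, all $P_{q}$ and $N_{q}$ are continuous on $W^{s}$ for all $s\geq 0$.
\end{corollary}

\emph{Remark:} For index $\eta<1$, the bound $\eta/(2(1-\eta))$ in \eqref{range} improves the bound $\eta/2$ of \cite{BC00}. On the worm domains, $P_{0}$ is not continuous for $s\geq\eta/(1-\eta)$ (\cite{Bar92, Liu19}). So our bound is correct within a factor of two. We do not determine the best constant when $\eta<1$.

\smallskip

The commutator method of \cite{BS91, LS} is not suited to our setting. It involves two derivatives of a defining function at the boundary, and each Sobolev order costs a further one. We work in the interior instead, with norms weighted by powers of $\delta$. The problem reduces to the regularity of a form $H$ with harmonic coefficients. A version of Bell's operator (\cite{Bell81}) for forms shows that the scaled normal derivatives $H_{j}$ of $H$ are nearly orthogonal to $\ker\db$ (Lemma \ref{bell}). We choose a linear combination of the $H_{j}$ that imitates a scaled derivative of order $2s$. After multiplication by a weight of size $\delta^{-2s}$, built from the index (Proposition \ref{weight}), this combination is nearly $\db$--closed. H\"ormander's estimate then bounds it. This last mechanism is the one in \cite{BC00}; applying it to a derivative of order $2s$, rather than to $H$, is what removes the barrier at $s=1/2$.

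\smallskip

Section \ref{pre} sets up the function spaces and proves the lemmas in which the smoothness of the boundary is used. The index enters in section \ref{index}. Theorems \ref{main} and \ref{sharp} are proved in sections \ref{proof} and \ref{examples}.

\section{Notation and Preliminaries}\label{pre}

Until section \ref{examples}, $\Omega$ is as in Theorem \ref{main}, and $\gamma=\frac12\min\{r-1,1\}$. We write $\partial_{j}=\partial/\partial z_{j}$, $\nabla^{j}$ for the derivatives of order $j$, $\nb$ for the barred first order derivatives, and $\vartheta$ for the formal adjoint of $\db$. Derivatives act on the Euclidean coefficients of a form. For a vector field $X=\sum X^{j}\partial_{j}$, we set
\[
X^{(m)}=\sum X^{j_{1}}\cdots X^{j_{m}}\,\partial_{j_{1}}\cdots\partial_{j_{m}}.
\]
The relation $u\perp\ker\db$ always refers to $L^{2}(\Omega)$; in positive degree it means $\dbs u=0$. For the $L^{2}$ theory, see \cite{CS01, Str10}. With $S_{q}=\dbs N_{q}$ and $S_{n+1}=0$, we have
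\begin{equation}\label{NS}
\db N_{q}=S_{q+1}^{*},\qquad N_{q}=S_{q}^{*}S_{q}+S_{q+1}S_{q+1}^{*}.
\end{equation}
We also have
\begin{equation}\label{KM}
\|\nb u\|^{2}\leq\|\db u\|^{2}+\|\dbs u\|^{2},\qquad u\in\dom(\db)\cap\dom(\dbs).
\end{equation}
On smooth domains, this follows from the Kohn--Morrey formula. In general, exhaust $\Omega$ by smooth pseudoconvex domains $\Omega_{\nu}$, and apply \eqref{KM} there to $u_{\nu}=S^{\nu}_{q+1}\db u+(S^{\nu}_{q})^{*}\dbs u$. These forms are bounded in $L^{2}$, $\db u_{\nu}=\db u$, and $\dbs u_{\nu}=(I-P^{\nu}_{q-1})\dbs u$. Weak limits of $P^{\nu}_{q-1}\dbs u$ are closed, hence orthogonal to $\dbs u$, so $\|P^{\nu}_{q-1}\dbs u\|\to 0$. Therefore $u_{\nu}\to u$ weakly, and \eqref{KM} follows.

\smallskip

For real $\sigma$, let $V^{\sigma}=\{u:\delta^{-\sigma}u\in L^{2}(\Omega)\}$, and
\begin{align*}
\cW^{\sigma}&=\{u\in C^{\infty}(\Omega):\nabla^{j}u\in V^{\sigma-j}\text{ for all large }j\},\\
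\cV^{\sigma}&=\{u\in C^{\infty}(\Omega):\nabla^{j}u\in V^{\sigma-j}\text{ for all }j\geq 0\}.
\end{align*}
Hardy's inequality says that $\nabla u\in V^{\sigma-1}$ implies $u\in V^{\sigma}$ if $\sigma<1/2$, or if $\sigma>1/2$ and $u$ has trace zero. So if $u\in\cW^{\sigma}$, then
\begin{equation}\label{hardy}
\nabla^{j}u\in V^{\sigma-j}\ \text{ if } j>\sigma-\tfrac12,\qquad \nabla^{j}u\in\bigcap_{b<1/2}V^{b}\ \text{ otherwise}.
\end{equation}
In particular, $\cW^{\sigma}=\cV^{\sigma}$ for $\sigma<1/2$. Note also that $\cV^{1}\subset W^{1}_{0}$.

\begin{lemma}\label{spaces}
(a) For $\sigma\geq 0$, we have $\cW^{\sigma}\subset W^{\sigma}\subset\cW^{\sigma}+V^{\sigma}$.

(b) Let $\Delta u\in\cW^{\sigma-2}$. If $u$ belongs to $V^{\sigma}$, or is a sum of first derivatives of elements of $V^{\sigma+1}$, then $u\in\cV^{\sigma}$. If $\sigma\geq 0$ and $u\in W^{\sigma}$, then $u\in\cW^{\sigma}$.
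\end{lemma}

\begin{proof}
The first inclusion follows from \eqref{hardy} and the fact that $u\in L^{2}$ and $\nabla u\in V^{b-1}$, $0<b<1$, imply $u\in W^{b}$ (\cite{CS01}, Appendix C). For the second, take Whitney balls $B$ whose halves cover $\Omega$, the usual partition of unity $\chi_{B}$ subordinate to the halves, and an integer $m>\sigma$. Let $\pi_{B}$ be the projection in $L^{2}(B)$ onto polynomials of degree less than $m$, and $Eu=\sum\chi_{B}\pi_{B}u$. For $b=0$, and by Poincar\'e's inequality for $b=m$, the maps $I-E:W^{b}\to V^{b}$ and $\nabla^{j}E:W^{b}\to V^{b-j}$, $j\geq m$, are bounded. Interpolate to $b=\sigma$.

For (b), we have $\Delta^{j}u\in V^{\sigma-2j}$ for large $j$. Rescale the interior estimate $\|u\|_{W^{2j}(\frac12B)}\leq C(\|\Delta^{j}u\|_{L^{2}(B)}+\|u\|_{W^{-1}(B)})$ from the unit ball to the Whitney balls, and sum. This proves the first assertion. The second follows from it and (a).
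\end{proof}

Let $\cS$ be the class of $a\in C^{\infty}(\Omega)$ with $|\nabla^{j}a|\leq C_{j}(1+\delta^{r-1-j})$ for all $j\geq 0$. When $\alpha=1$, we require in addition that for $j\geq r$, the measure
\begin{equation}\label{carleson}
\delta^{2(j-r)+1}|\nabla^{j}a|^{2}\,dV
\end{equation}
gives mass at most $C_{j}R^{2n-1}$ to every ball of radius $R$. Then $\cS$ is an algebra, stable under composition with smooth functions. (For \eqref{carleson}, note that a product of two or more derivatives of positive orders, of total order $j\geq r\geq 2$, is $O(\delta^{r-j})$.) Gradients of elements of $\cS$ are $O(\delta^{2\gamma-1})$.

\begin{lemma}\label{deffn}
$\Omega$ has a $C^{1}$ defining function $\rho$ with $\nabla\rho\in\cS$.
\end{lemma}

\begin{proof}
By a partition of unity, it suffices to work where $\Omega=\{x_{2n}<g(x')\}$, with $g\in C^{k,\alpha}$. Let $d$ be a regularized distance, so $d\approx\delta$ and $|\nabla^{j}d|\leq C_{j}\delta^{1-j}$ (\cite{Ste70}, Chapter VI). Let $\theta$ be a test function on $\mathbb{R}^{2n-1}$ with integral one and vanishing moments of orders $1,\dots,\lfloor r\rfloor$, and $\theta_{y}=y^{1-2n}\theta(\cdot/y)$. In $\Omega$, set $\rho=x_{2n}-G(x',d)$, where $G(x',y)=g*\theta_{y}(x')$.

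The pure $x'$--derivatives of $G$ of order at most $r$ are bounded. Every other derivative, of order $j$, has the form $y^{-j}g*\psi_{y}$, where the test function $\psi$ annihilates polynomials of degree at most $r$. Thus $g*\psi_{y}=O(y^{r})$. So $\rho$ agrees with $x_{2n}-g$ to first order at $b\Omega$, and the chain rule gives
\[
|\nabla^{j}\rho|\leq C_{j}\Big(1+\delta^{-j}\sum_{\psi}|g*\psi_{d}(x')|\Big)\leq C_{j}'(1+\delta^{r-j}),
\]
with a finite sum. If $\alpha=1$, then $\nabla^{r}g\in L^{\infty}$, so $|y^{-r}g*\psi_{y}|^{2}dx'dy/y$ is a Carleson measure (\cite{Ste93}, IV.4). As $y\partial_{y}(g*\psi_{y})$ has the same form as $g*\psi_{y}$, the value $|g*\psi_{d}|^{2}$ is dominated by averages of such squares over $d\leq y\leq 2d$. This gives the bound on \eqref{carleson} for balls centered on $b\Omega$. On Whitney balls and their subballs, the pointwise estimate suffices.
\end{proof}

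We fix this $\rho$ and write $t=-\rho$. The interval $I_{r}$ comes from the next lemma.

\begin{lemma}\label{mult}
Let $\sigma\in I_{r}$ or $\sigma<0$. If $a\in\cS$ and $u\in\cW^{\sigma-\gamma}$, then $\nabla^{l}a\,\nabla^{j}u\in\cW^{\sigma-l-j}$ for $l\geq 1$, $j\geq 0$. Consequently, $\cS\cdot\cW^{\sigma}\subset\cW^{\sigma}$ and $t\,\cW^{\sigma-1}\subset\cW^{\sigma}$.
\end{lemma}

\begin{proof}
By Leibniz' rule, it is enough to show that the product lies in $V^{\sigma-l-j}$ when $l+j$ is large. If $j>\sigma-\gamma-1/2$, use \eqref{hardy} and $|\nabla^{l}a|\leq C\delta^{\gamma-l}$. Otherwise $l$ is large, and \eqref{hardy} puts the product into $V^{b+r-1-l}$ for all $b<1/2$. This suffices unless $j=0$ and $\sigma=r-1/2$. In that case $\alpha=1$ and $u\in W^{1}$, and we must show that $|u|^{2}$ is integrable against \eqref{carleson}. But $|u|^{2}\in W^{1,1}$, and $W^{1,1}$ embeds into $L^{1}$ of any measure with the stated growth (\cite{Maz11}, section 1.4).
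\end{proof}

We use the following regularity theorem for the Dirichlet problem on $C^{k,\alpha}$ domains (\cite{Hac92}, Theorem 9.1.16): for $1\leq\sigma<r$, $\sigma\neq 3/2$, the solution operator $W^{-1}\to W^{1}_{0}$ of $\Delta$ maps $W^{\sigma-2}$ continuously to $W^{\sigma}$. For such $\sigma<2$, Hardy's inequality gives $V^{\sigma-2}\subset W^{\sigma-2}$. If $r>3/2$, interpolation then shows that $V^{-1/2}$ is mapped to $W^{3/2}$. With Lemma \ref{spaces}, we get
\begin{equation}\label{dirichlet}
a\in W^{1}_{0},\quad\Delta a\in\cW^{\sigma-2}\quad\Longrightarrow\quad a\in\cW^{\sigma},\qquad 1\leq\sigma<r.
\end{equation}

\smallskip

Fix a $(1,0)$ vector field $Z$ with coefficients in $C^{\infty}(\C^{n})$ and $Z\rho\neq 0$ on $b\Omega$. Let $X=Z/Z\rho$ near $b\Omega$, continued smoothly into $\Omega$, and $L_{j}=\partial_{j}-(\partial_{j}\rho)X$. These fields have coefficients in $\cS$, and near $b\Omega$ we have $Xt=-1$ and $L_{j}t=0$. If $L$ is any of them, integration by parts gives
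\begin{equation}\label{ibp}
\big|\,\|Lf\|^{2}-\|\overline{L}f\|^{2}\big|\leq C\int_{\Omega}\delta^{2\gamma-1}|f||\nabla f|,\qquad f\in\cV^{1}.
\end{equation}
Let $\iota_{j}u=\sum'_{K}u_{jK}\,d\overline{z}_{K}$, so that $\vartheta=-\sum\iota_{j}\partial_{j}$. The normal component of $u$ is $\iota u=\sum(\partial_{j}\rho)\iota_{j}u$. On functions, $\iota$ and $\vartheta$ are zero.

The next lemma is our substitute for the familiar fact that barred and complex tangential derivatives are harmless (\cite{BS91}).

\begin{lemma}\label{benign}
Let $\sigma\in I_{r}$, and let $H\in\cW^{\sigma-\gamma}$ be a $(0,q)$--form with $\db H,\vartheta H\in\cW^{\sigma-1}$. Of the properties
\begin{equation}\label{three}
\iota H\in\cW^{\sigma},\qquad\nb H\in\cW^{\sigma-1},\qquad L_{l}\nabla^{j}H\in\cW^{\sigma-j-1}\ \text{ for all } l,j,
\end{equation}
each of the first two implies all three.
\end{lemma}

\begin{proof}
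Let $U$ be a derivative of $H$ of large order $j$, and $b=\sigma-j$. Then $U\in\cV^{b-\gamma}$ and $\db U,\vartheta U\in V^{b-1}$. By Lemma \ref{mult}, the three properties say, respectively, that for all such $U$: (i) $\iota U\in V^{b}$, (ii) $\nb U\in V^{b-1}$, (iii) $L_{l}U\in V^{b-1}$.

Let $\omega=t^{2-2b}\chi(t/\tau)^{2}$, where the smooth function $\chi$ vanishes near $0$ and equals $1$ on $[1,\infty)$. Two integrations by parts give
\begin{multline*}
\int\omega|\nb U|^{2}=\int\omega\big(|\db U|^{2}+|\vartheta U|^{2}\big)+\sum_{l,\nu}\int\frac{\partial^{2}\omega}{\partial z_{l}\partial\overline{z}_{\nu}}\langle\iota_{l}U,\iota_{\nu}U\rangle\\
-2\re\sum_{l}\int(\partial_{l}\omega)\langle\iota_{l}U,\vartheta U\rangle .
\end{multline*}
The last two integrands, once summed, are $O(\delta^{-2b}|\iota U|^{2}+\delta^{2\gamma-2b}|U|^{2}+\delta^{2-2b}|\vartheta U|^{2})$, uniformly in $\tau$. Letting $\tau\to 0$ shows that (i) implies (ii). Estimate \eqref{ibp}, for $L=L_{l}$ and $f=\omega^{1/2}U$, shows that (ii) implies (iii). Finally, $\iota XU=-\vartheta U-\sum\iota_{l}L_{l}U$. So (ii) and (iii) give $\iota\nabla U\in V^{b-1}$, which is (i) at order $j+1$.
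\end{proof}

The boundary condition will be used in the following form:
\begin{equation}\label{trace}
\sigma>\tfrac12,\ \ e\in V^{\sigma},\ \ v+e\in\dom(\dbs),\ \ \iota v\in\cW^{\sigma}\quad\Longrightarrow\quad\iota v\text{ has trace zero}.
\end{equation}
Indeed, test $\dbs(v+e)$ against $\max\{1-t/\tau,0\}f$, with $f$ smooth on $\overline{\Omega}$. This shows that $\tau^{-1}\int_{t<\tau}\langle\iota(v+e),f\rangle\to 0$ as $\tau\to 0$. The contribution of $e$ is $O(\tau^{\sigma-1/2})$, and that of $v$ tends to $\int_{b\Omega}\langle\iota v,f\rangle/|\nabla\rho|$.

\begin{lemma}\label{bell}
Let $\sigma\in I_{r}$, $\sigma\neq 1/2$. Suppose $u=v+e\perp\ker\db$, where $e\in V^{\sigma}$, $v\in\cW^{0}\cap\cW^{\sigma-\gamma}$, $\iota v\in\cW^{\sigma}$, and $\vartheta v\in\cW^{\sigma-1}$. For every integer $m>\sigma$, there is $w\in\dom(\dbs)$ with
\[
u-\dbs w-\frac{t^{m}}{m!}X^{(m)}v\in V^{\sigma}.
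\]
If $v\in\cW^{\sigma}$, then $w\in\cW^{\sigma}$.
\end{lemma}

\begin{proof}
Let $\xi$ denote exterior multiplication by $\sum X^{j}d\overline{z}_{j}$, and $D=-(\vartheta\xi+\xi\vartheta)$. Then $D-X$ is of order zero, with coefficients linear in $\nabla X$. By Lemma \ref{mult}, $D$ maps $\cW^{b}$ to $\cW^{b-1}$ for $b\leq\sigma$. Near $b\Omega$,
\[
[\vartheta,t]=\iota,\qquad\iota\xi+\xi\iota=1,\qquad[D,\vartheta]=0,\qquad[D,t]=-1,
\]
and hence $[D,\iota]=0$. Set
\[
w=\sum_{j=1}^{m}\frac{t^{j}}{j!}\,\xi D^{j-1}v,\qquad R=\sum_{j=0}^{m-1}\frac{t^{j}}{j!}\,D^{j}\iota v.
\]
Then $w\in\cV^{1}\subset\dom(\dbs)$, and the last assertion follows from Lemma \ref{mult}. The commutation relations give telescoping sums: near $b\Omega$,
\begin{equation}\label{telescope}
v-\vartheta w=\frac{t^{m}}{m!}D^{m}v+\xi R+\sum_{j=1}^{m}\frac{t^{j}}{j!}\,\xi D^{j-1}\vartheta v,\qquad DR=\frac{t^{m-1}}{(m-1)!}D^{m}\iota v.
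\end{equation}
The difference $DX^{(j)}v-X^{(j+1)}v$ is a sum of terms $a\,\nabla a'\,\nabla^{j}v$ with $a,a'\in\cS$. So by Lemma \ref{mult} and induction, $D^{m}v-X^{(m)}v\in\cW^{\sigma-m}\subset V^{\sigma-m}$. Since $\vartheta v=-\vartheta e$, Lemma \ref{spaces}(b) gives $\vartheta v\in\cV^{\sigma-1}$, and the sum in \eqref{telescope} lies in $V^{\sigma}$. It remains to prove that $R\in V^{\sigma}$.

We know that $R\in\cW^{\sigma}$ and $DR\in V^{\sigma-1}$. If $\sigma<1/2$, we are done. Otherwise, \eqref{trace} and Hardy's inequality put $\iota v$, and hence $R$, into $\cV^{\min\{\sigma,5/4\}}$. In view of Lemma \ref{spaces}(b), it now suffices to show that
\[
R\in\cV^{b},\quad 1<b<b'\leq\min\{\sigma,b+\gamma\}\quad\Longrightarrow\quad R\in V^{b'}.
\]
Here $XR=DR+O(\delta^{2\gamma-1}|R|)\in V^{b'-1}$. After multiplying by a cutoff, we may assume that $Xt=-1$ on the support of $R$. Let $\mu(t)=(2-2b)\log t+2(b-b')\log(t+\tau)$ and $f=e^{\mu/2}R\in\cV^{1}$. Then $e^{\mu/2}XR=Xf+\frac12\mu'f$, and
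\[
\|Xf+\tfrac12\mu'f\|^{2}-\|\overline{X}f-\tfrac12\mu'f\|^{2}=\|Xf\|^{2}-\|\overline{X}f\|^{2}+\frac12\int\mu'\,(X+\overline{X})|f|^{2}.
\]
Integrating the last term by parts and using \eqref{ibp}, we get
\[
\int\mu''|f|^{2}\leq\int e^{\mu}|XR|^{2}+C\int\delta^{2\gamma-2b'}|R|\,(|R|+\delta|\nabla R|).
\]
The right hand side is bounded as $\tau\to 0$, and $\mu''\geq(2b-2)t^{-2}$. Thus $R\in V^{b'}$.
\end{proof}

\section{Diederich--Forn\ae ss index and weighted estimates}\label{index}

For $A>0$, let $\cP(A)$ be the class of locally bounded functions $\phi$ such that $-e^{-\phi/A}$ is plurisubharmonic. For smooth $\phi$, this is the self bounded gradient condition $i\partial\phi\wedge\db\phi\leq A\,i\partial\db\phi$ (see \cite{McN02}). The class increases with $A$, $c\,\cP(A)=\cP(cA)$, and $\cP(A)+\cP(B)\subset\cP(A+B)$. It is stable under addition of constants, holomorphic substitutions, maxima, and averages, hence also under mollification and regularized maxima.

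The index provides $\phi$ in such a class with $\phi+\log t$ merely bounded. We need this sum to be nearly constant on Whitney balls, in the $C^{2}$ sense.

\begin{proposition}\label{weight}
Let $0<\eta<DF(\Omega)$. There is $c>0$ such that for every $\e>0$ there is $\varphi\in C^{\infty}(\Omega)\cap\cP(1/\eta)$ with $i\partial\db\varphi\geq c\,i\partial\db|z|^{2}$, for which $h=\varphi+\log t$ is bounded and
\begin{equation}\label{slow}
\delta|\nabla h|+\delta^{2}|\nabla^{2}h|\leq\e\qquad\text{near }b\Omega.
\end{equation}
\end{proposition}

\begin{proof}
There are $\eta_{0}>\eta$ and $\phi\in\cP(1/\eta_{0})$, defined near $b\Omega$, with $\phi+\log t$ bounded. Let $\e$ be small. Constants $C$ do not depend on $\e$. We work in a strip along $b\Omega$ whose width does, and $o(\cdot)$ refers to approach to $b\Omega$ with $\e$ fixed. It suffices to obtain \eqref{slow} with $C\e^{1/3}$ in place of $\e$.

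\smallskip

\emph{Local envelopes.} Let $\ell_{z}=2\partial\rho(z)$, so that $\rho(z+v)=\rho(z)+\re\ell_{z}(v)+o(|v|)$ uniformly. Cover $b\Omega$ by finitely many balls $U_{j}$, with vectors $e_{j}$ such that $|\ell_{z}(e_{j})-1|<1/2$ on $U_{j}$. Let $R$ be large. For $z\in U_{j}\cap\Omega$, call $(\zeta,a,b)\in\C\times\mathbb{R}\times\C^{n}$ admissible if
\[
z+\zeta e_{j}\notin\Omega,\qquad|\zeta|\leq R\,t(z),\qquad R^{3}\leq a\leq R^{5},\qquad|b|\leq R.
\]
Then $\re(\zeta\ell_{z}(e_{j}))\geq(1-o(1))t(z)$. So $|\arg\zeta|<2\pi/3$, $|\zeta|\geq t(z)/2$, and the point $z'=z-\zeta(ae_{j}+b)$ satisfies $t(z')\geq a\,t(z)/2$. Let $\phi_{j}(z)$ be the maximum, over admissible triples, of
\[
\Psi=\phi(z')+\log a-\e\Big(|\log(a/R^{4})|+\log(1+|b|)+2\log\re\sqrt{\zeta}\Big).
\]
It is upper semicontinuous. Put $h_{j}=\phi_{j}+(1+\e)\log t$. We have
\[
\Psi+(1+\e)\log t(z)\leq C-\e\Big(|\log(a/R^{4})|+\log(1+|b|)+\log\frac{2|\zeta|}{t(z)}\Big).
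\]
For the admissible triple $(3t(z),R^{4},0)$, the left hand side is at least $-C$. Here $C$ does not depend on $R$, and we now take $R=e^{4C/\e}$. Then $|h_{j}|\leq C$, and every maximizing triple satisfies
\begin{equation}\label{room}
|\zeta|\leq R^{1/2}t(z),\qquad R^{7/2}\leq a\leq R^{9/2},\qquad|b|\leq R^{1/2}.
\end{equation}

We claim that $\phi_{j}\in\cP(A)$, where $A=1/\eta_{0}+2\e$. We use the local maximum principle (\cite{Slo81}): if $K\subset\C^{2}$ is closed with pseudoconvex complement, $Q$ is a closed bidisc, and $f$ is plurisubharmonic near $K\cap Q$, then the maximum of $f$ on $K\cap Q$ is attained on $K\cap bQ$. Let $z$ vary in a complex line, let $\Delta$ be a small closed disc about $z_{0}$ in this line, and take
\[
K=\{(z,\zeta):z+\zeta e_{j}\notin\Omega\},\qquad Q=\Delta\times\{|\zeta|\leq Rt(z_{0})/2\}.
\]
Since $-\log\re\sqrt{\zeta}\in\cP(1)$, the function $\Psi^{*}(z,\zeta)=\max_{a,b}\Psi$ is in $\cP(A)$ near $K\cap Q$. Apply the principle to $f=-e^{-\Psi^{*}/A}-\re g(z)$, with $g$ a holomorphic polynomial. By \eqref{room}, the maximum of $f$ is that of $-e^{-\phi_{j}/A}-\re g$ on $\Delta$, and it is not attained where $|\zeta|=Rt(z_{0})/2$. So it is attained over $b\Delta$. This proves the claim.

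\smallskip

\emph{Comparison.} We show that
\begin{equation}\label{compare}
h_{l}(\tilde z)\geq h_{j}(z)-C\e\qquad\text{if }z\in U_{j},\ \ \tilde z\in U_{l},\ \ |z-\tilde z|\leq\delta(z)/2.
\end{equation}
Let $(\zeta,a,b)$ be maximizing for $\phi_{j}(z)$, and put $\kappa=(1+\e)t(\tilde z)/t(z)\approx 1$. Define $(\tilde\zeta,\tilde a,\tilde b)$ by
\[
\tilde\zeta\,\ell_{z}(e_{l})=\kappa\zeta\,\ell_{z}(e_{j}),\qquad\tilde a=a/\kappa,\qquad\tilde z-\tilde\zeta\tilde b=z-\zeta b.
\]
Then $\rho(\tilde z+\tilde\zeta e_{l})\geq(\e-o(1))t(\tilde z)>0$, $|\tilde\zeta|\approx|\zeta|$, and $|\tilde b|\leq C(1+|b|)$. The corresponding point $\tilde z'=\tilde z-\tilde\zeta(\tilde ae_{l}+\tilde b)$ satisfies
\[
z'=\tilde z'+v,\qquad v=\tilde\zeta\tilde ae_{l}-\zeta ae_{j},\qquad\ell_{z}(v)=0,\qquad|v|\leq CR^{6}t(z).
\]
For any fixed $T>1$, and $z$ close enough to $b\Omega$, we thus have $1/2\leq t(\tilde z'+wv)/t(z')\leq 2$ on the disc $|w|\leq T$. The subharmonic function $w\mapsto\phi(\tilde z'+wv)$ therefore oscillates by at most $C$ there. By the three circles theorem, its maxima over $|w|\leq 1$ and over $|w|\leq R^{-6}$ differ by at most $C\log R/\log T$, which is less than $\e$ for large $T$. So $\phi(\tilde z'+wv)\geq\phi(z')-\e$ for some $|w|\leq R^{-6}$. As $|wv/\tilde\zeta|\leq C$, \eqref{room} shows that $(\tilde\zeta,\tilde a,\tilde b-wv/\tilde\zeta)$ is admissible for $\phi_{l}(\tilde z)$. It gives $\phi_{l}(\tilde z)\geq\phi_{j}(z)-\log\kappa-C\e$, and \eqref{compare} follows.

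\smallskip

\emph{Gluing and smoothing.} We follow Richberg's method (see \cite{Dem}, I.5.E). Choose $\chi_{j}\in C^{\infty}_{0}(U_{j})$, $0\leq\chi_{j}\leq 1$, with $\max_{j}\chi_{j}=1$ near $b\Omega$. For a large constant $C_{1}$ and a small $c>0$, set
\[
\phi_{*}=(1+\e)^{-1}\max_{j}\big(\phi_{j}+C_{1}\e\chi_{j}+c|z|^{2}\big).
\]
By \eqref{compare}, the $j$--th function does not contribute near $bU_{j}$. If $\e$ is small compared to $c$, then $C_{1}\e\chi_{j}+c|z|^{2}\in\cP(Cc)$. Thus $\phi_{*}\in\cP(1/\eta_{0}+Cc)$. Moreover, $|\phi_{*}+\log t|\leq C_{0}$, with $C_{0}$ independent of $\e$, and $\phi_{*}+\log t$ oscillates by at most $C\e$ on each ball $B(z,\delta(z)/10)$.

Let $\mu=\e^{1/3}$. For large integers $\nu$, let $\phi^{\nu}$ be the mollification of $\phi_{*}$ at radius $\mu e^{-\nu}$, on the layer $\{|\log t+\nu|<C_{0}+3\}$. There $\delta\approx e^{-\nu}$. Mollifying $-\log t$ and $\phi_{*}+\log t$ separately gives
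\[
|\phi^{\nu}-\phi_{*}|\leq C\mu,\qquad\delta^{j}|\nabla^{j}(\phi^{\nu}+\log t)|\leq C(\mu+\e\mu^{-j})\leq C\mu,\quad j=1,2.
\]
Let $f_{\nu}=\phi^{\nu}-C_{2}\mu(\phi^{\nu}-\nu)^{2}$. It obeys derivative bounds of the same kind, and it lies in $\cP(1/\eta_{0}+Cc)$ for small $\e$. Near the edge of the layer, $|\phi_{*}-\nu|\geq 2$, whereas $|\phi_{*}-\nu'|\leq 1/2$ for some integer $\nu'$. So $f_{\nu}\leq f_{\nu'}-3\mu$ there, if the constant $C_{2}$ is large.

The regularized maximum $f$ of the $f_{\nu}$, of width $\mu$, is therefore smooth. The regularized maximum commutes with adding $\log t$ to all arguments, and its first and second derivatives are $O(1)$ and $O(1/\mu)$. Hence $\delta^{j}|\nabla^{j}(f+\log t)|\leq C\mu$ for $j=1,2$. Extend $f$ to $\Omega$ by taking its regularized maximum with a large constant, and add $c|z|^{2}$. If $c$ was fixed so that $1/\eta_{0}+Cc\leq 1/\eta$, the result is the required $\varphi$.
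\end{proof}

For such a $\varphi$ and $\tau>0$, set
\[
\varphi_{\tau}=-\eta^{-1}\log(e^{-\eta\varphi}+\tau).
\]
These functions are bounded, smooth, strictly plurisubharmonic, and in $\cP(1/\eta)$. They increase to $\varphi$ as $\tau\to 0$.

For smooth strictly plurisubharmonic $\lambda$, write $(u,v)_{\lambda}=\int\langle u,v\rangle e^{\lambda}$ (note the sign), and $\|u\|_{\lambda}$ for the corresponding norm. Let $|\cdot|_{[\lambda]}$ be the pointwise norm on forms dual to $\big(\sum\lambda_{z_{j}\overline{z}_{l}}\langle\iota_{j}u,\iota_{l}u\rangle\big)^{1/2}$. For a $(0,1)$--form $\beta$, Cauchy--Schwarz gives
\begin{equation}\label{wedge}
|\beta\wedge u|_{[\lambda]}\leq|\beta|_{[\lambda]}|u|.
\end{equation}
Also, $|\db\lambda|^{2}_{[\lambda]}\leq A$ if $\lambda\in\cP(A)$, and $|u|^{2}_{[\varphi]}\leq|u|^{2}/c$. H\"ormander's theorem (\cite{Dem}, VIII.6) solves $\db v=g$, for closed $g$, with $\|v\|_{-\lambda}^{2}\leq\int|g|^{2}_{[\lambda]}e^{-\lambda}$ whenever this integral is finite. Part (b) below is a variant of the argument of \cite{BC00}.

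\begin{proposition}\label{orth}
Let $\sigma\geq 0$.

(a) If $u\in V^{\sigma}$ and $u\perp\ker\db$, then $(u,G)=0$ for all closed $G\in V^{-\sigma}$, and $u=\dbs w$ for some $w\in V^{\sigma}$.

(b) Let $\lambda$ be smooth and strictly plurisubharmonic, with $\lambda-2\sigma\varphi$ bounded. If $U,E\in V^{\sigma}$, $U$ is smooth, and $U+E\perp\ker\db$, then
\[
\|U\|_{\lambda}\leq\|E\|_{\lambda}+\Big(\int|\db U+\db\lambda\wedge U|^{2}_{[\lambda]}\,e^{\lambda}\Big)^{1/2}.
\]
\end{proposition}

\begin{proof}
(a) The case $\sigma=0$ is standard, so let $\sigma>0$. Take $\chi_{\nu}=\chi(\varphi-\nu)$, where $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. The form $\db\chi_{\nu}\wedge G$ is closed and compactly supported, and $|\db\chi_{\nu}\wedge G|_{[\varphi]}\leq C|G|$. Solve $\db v_{\nu}=\db\chi_{\nu}\wedge G$ with the bounded weight $2\sigma\varphi_{\tau}$, where $\tau$ is small depending on $\nu$. Then $v_{\nu}\in L^{2}$, and
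\[
\int|v_{\nu}|^{2}e^{-2\sigma\varphi}\leq\int|v_{\nu}|^{2}e^{-2\sigma\varphi_{\tau}}\leq C\int_{\varphi\geq\nu}|G|^{2}e^{-2\sigma\varphi}\to 0.
\]
So the closed $L^{2}$ forms $\chi_{\nu}G-v_{\nu}$ converge to $G$ in $V^{-\sigma}$, and $(u,G)=0$.

Now let $f\in\dom(\db)$, and solve $\db v=\db f$ with the weight $2\sigma\varphi$. By what we have just shown, $|(u,f)|=|(u,v)|\leq C\|\delta^{\sigma}\db f\|$. The Riesz representation theorem gives $w\in V^{\sigma}$ with $(u,f)=(w,\db f)$ for all such $f$.

(b) We may assume that the integral is finite. In $L^{2}(e^{-\lambda})$, write $e^{\lambda}U=G+v$, with $G$ the orthogonal projection onto the closed forms. Then $\|G\|_{-\lambda}\leq\|U\|_{\lambda}$, and by H\"ormander's theorem, $\|v\|_{-\lambda}^{2}$ is at most the integral. By (a), $0=(U+E,G)=\|U\|_{\lambda}^{2}-(U,v)+(E,G)$. Apply Cauchy--Schwarz.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

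\begin{proof}[Proof of Theorem \ref{main}]
Let $s>0$ satisfy \eqref{range}. We may assume $s\neq 1/2$: if $1/2$ satisfies \eqref{range}, so do slightly larger exponents, and we can interpolate. Fix $\eta<DF(\Omega)$ with
\begin{equation}\label{eta}
2s(1-\eta)/\eta<1.
\end{equation}
Let $u\in L^{2}_{(0,q)}(\Omega)$ satisfy
\begin{equation}\label{system}
\db(u-f)=g_{1},\qquad\dbs u=g_{2},\qquad f,g_{1},g_{2}\in W^{s}.
\end{equation}
When $q=0$, the second equation is to mean $u\perp\ker\db$ and $g_{2}=0$. We will show that $u\in W^{s}$. Applied to $u=(I-P_{q})f$, this shows that all $P_{q}$ preserve $W^{s}$. It then applies, for $g\in W^{s}$, to $u=S_{q+1}g$, where $\db u=P_{q+1}g$, and to $u=S_{q}^{*}g$, where $\db u=0$ and $\dbs u=(I-P_{q-1})g$. The theorem follows from \eqref{NS} and the closed graph theorem.

\smallskip

\emph{Step 1: reduction to harmonic coefficients.} Extend $f,g_{1},g_{2}$ to compactly supported forms in $W^{s}(\C^{n})$ by Stein's extension operator. Let $\mathcal{G}$ be convolution with the fundamental solution of $\db\vartheta+\vartheta\db=-\Delta/4$, and put
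\[
F=\mathcal{G}(\vartheta\db f+\vartheta g_{1}+\db g_{2})\in W^{s},\qquad H=u-F.
\]
Then $\Delta H=0$ in $\Omega$, $\db H=g_{1}-\mathcal{G}\db\vartheta g_{1}$, and $\vartheta H=g_{2}-\mathcal{G}\vartheta\db g_{2}$. By Lemma \ref{spaces}(b),
\begin{equation}\label{H}
H\in\cW^{0},\qquad\db H,\ \vartheta H\in\cW^{s}.
\end{equation}
We must show that $H\in\cW^{s}$.

The form $g_{2}$ is orthogonal to $\ker\db$ and lies in $\cW^{s}+V^{s}$. Lemma \ref{bell} gives $w\in\cW^{s}$ with $g_{2}-\dbs w\in V^{s}$. Proposition \ref{orth}(a) gives $w'\in V^{s}$ with $g_{2}-\dbs w=\dbs w'$. (For $q=0$, take $w=w'=0$.) Thus, with $F'=F-w-w'$,
\begin{equation}\label{perp}
H+F'\perp\ker\db,\qquad F'\in\cW^{s}+V^{s}.
\end{equation}

\smallskip

\emph{Step 2: a first gain.} Let $0<\sigma_{0}<\min\{s,\eta/2\}$. For small $c'>0$, the bounded weights $\lambda=2\sigma_{0}\varphi_{\tau}+c'|z|^{2}$ lie in $\cP(A)$, with $A<1$ independent of $\tau$. Proposition \ref{orth}(b), with $\sigma=0$, gives
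\[
(1-\sqrt{A})\|H\|_{\lambda}\leq\|F'\|_{\lambda}+C\|\db H\|_{\lambda}.
\]
By \eqref{hardy}, $F'$ and $\db H$ belong to $V^{\sigma_{0}}$. Letting $\tau\to 0$ gives $H\in V^{\sigma_{0}}$, hence $H\in\cW^{\sigma_{0}}$.

\smallskip

\emph{Step 3: the harmless derivatives.} Suppose that
\begin{equation}\label{step}
H\in\cW^{s_{0}},\qquad 0<s_{0}<s_{1}\leq\min\{s,s_{0}+\gamma\},\qquad s_{1}\neq\tfrac12,\qquad 1\notin(s_{0},s_{1}).
\end{equation}
We claim that \eqref{three} holds with $\sigma=s_{1}$. By Lemma \ref{benign}, it suffices to verify one of its first two properties. For $q=0$, this is clear.

Let $q\geq 1$ and $s_{1}\leq 1$. The form $H_{f}=(I-P_{q})f-\mathcal{G}\vartheta\db f$ has harmonic coefficients and depends linearly on $f$. The map $f\mapsto\nb H_{f}$ is bounded from $L^{2}$ to $V^{-1}$ by interior estimates, and from $W^{1}$ to $L^{2}$ by \eqref{KM}. By interpolation, $\nb H_{f}\in V^{s_{1}-1}$. Applying \eqref{KM} to $u-(I-P_{q})f$ shows that $\nb(H-H_{f})\in L^{2}$. So $\nb H\in V^{s_{1}-1}$, and Lemma \ref{spaces}(b) gives $\nb H\in\cW^{s_{1}-1}$.

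In the remaining case, $s_{0}\geq 1$. Write $F=F_{1}+F_{2}$ with $F_{1}\in\cW^{s}$, $F_{2}\in V^{s}$. The form $a=\iota(H+F_{1})\in\cW^{1}$ lies in $W^{1}_{0}$ by \eqref{trace}. By Lemma \ref{mult}, $\Delta a=[\Delta,\iota]H+\Delta\iota F_{1}\in\cW^{s_{1}-2}$. Now \eqref{dirichlet} gives $a\in\cW^{s_{1}}$, and so $\iota H\in\cW^{s_{1}}$. This proves the claim.

We can now apply Lemma \ref{bell} to \eqref{perp}, with $\sigma=s_{1}$. For every integer $j>s$, it gives $e_{j}\in V^{s_{1}}$ with
\begin{equation}\label{perpj}
t^{j}X^{(j)}H+e_{j}\perp\ker\db.
\end{equation}

\smallskip

\emph{Step 4: the main estimate.} Fix $\sigma\in(0,s]$. We show that there is $\e>0$ such that \eqref{step} implies $H\in\cW^{s_{1}}$ whenever $s_{0}$ and $s_{1}$ are within $\e$ of $\sigma$.

Fix an integer $m>s$, and put $\|p\|_{*}^{2}=\int_{0}^{\infty}|p(x)|^{2}x^{-2\sigma}e^{-x}dx$. There is a real polynomial $p=\sum_{j=m}^{m'}p_{j}x^{j}$ with $\|p\|_{*}=1$ such that $\tilde p=xp'-2\sigma p$ satisfies
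\begin{equation}\label{theta}
\Theta:=\sqrt{2\sigma(1-\eta)/\eta}+\|\tilde p\|_{*}/\sqrt{2\sigma}<1.
\end{equation}
By \eqref{eta}, we only have to make $\|\tilde p\|_{*}/\|p\|_{*}$ small. This quotient vanishes for the function $x^{2\sigma}$. Cutting off near $0$ and $\infty$ makes it small for a function $x^{m}g$ with $g\in C^{\infty}_{0}(0,\infty)$. By the completeness of the Laguerre polynomials, there are polynomials $Q$ with $Q(0)=0$ and $Q'\to g'$ in $L^{2}(e^{-x/2}dx)$. Then $e^{-x/4}(Q-g)\to 0$ uniformly, and the quotients for $x^{m}Q$ converge to that for $x^{m}g$.

With $p$ fixed, take $\varphi$ from Proposition \ref{weight}, for a small $\e$ to be determined. Set
\[
\lambda=2s_{0}\varphi+2(s_{1}-s_{0})\varphi_{\tau},\qquad M=\sum_{j=m}^{m'}\delta^{j}|\nabla^{j}H|.
\]
Then $i\partial\db\lambda\geq 2s_{0}\,i\partial\db\varphi$, and $d\lambda=\lambda'd\varphi$ with $|\lambda'-2\sigma|\leq 2\e$. The norm $\|M\|_{\lambda}$ is finite, and $\lambda$ increases to $2s_{1}\varphi$ as $\tau\to 0$. It suffices to bound $\|M\|_{\lambda}$ uniformly in $\tau$. For then $\nabla^{m}H\in V^{s_{1}-m}$, and $H\in\cW^{s_{1}}$ by Lemma \ref{spaces}(b).

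From now on, $C$ and the constants in $O(\cdot)$ are independent of $\e$, $s_{0}$, $s_{1}$, and $\tau$, while $C_{\e}$ is only required to be independent of $\tau$. We write $A\equiv B$ if $|A-B|\leq C\e M+e$, with $e\in V^{s_{1}}$ independent of $\tau$. Then $\|A-B\|_{\lambda}\leq C\e\|M\|_{\lambda}+C_{\e}$. Errors on compact subsets of $\Omega$ can be put into $e$, so we only compute near $b\Omega$.

Let $Y=Z/Z\varphi=tX/(1+tXh)$ near $b\Omega$, continued smoothly into $\Omega$. Then $Y\varphi=1$. By \eqref{slow}, and because $t\nabla X$ and $t\nabla^{2}\rho$ tend to zero at $b\Omega$,
\begin{equation}\label{Y}
Y=tX+O(\e\delta),\qquad\nabla Y^{j}=X^{j}\nabla t+O(\e),\qquad\sum\varphi_{z_{j}\overline{z}_{l}}Y^{j}\overline{Y^{l}}=1+O(\e).
\end{equation}
For $m\leq j\leq m'$, put $H_{j}=Y^{(j)}H$. Let $H_{p}=\sum p_{j}H_{j}$, and define $H_{\tilde p}$ likewise. By \eqref{perpj},
\begin{equation}\label{perpp}
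H_{p}+E\perp\ker\db\qquad\text{for some }E\equiv 0.
\end{equation}
By Step 3, a derivative of $H$ of order $j\geq m$ in which one direction is barred, or is one of the $L_{l}$, belongs to $V^{s_{1}-j}$. Since $\partial_{l}=L_{l}+(\partial_{l}\rho)X$, it follows that
\begin{equation}\label{coercive}
M\leq C\sum_{j=m}^{m'}|H_{j}|+e,\qquad e\in V^{s_{1}}.
\end{equation}

We next compute the inner products of the $H_{j}$. By \eqref{Y}, $\sum\partial_{\nu}Y^{\nu}=-1+O(\e)$, and both $Y(Y^{\nu})$ and $\overline{Y}(Y^{\nu})$ equal $-Y^{\nu}+O(\e\delta)$. As $\nb H\in\cW^{s_{1}-1}$, we get
\[
YH_{j}\equiv H_{j+1}-jH_{j}\quad(j<m'),\qquad\overline{Y}H_{l}\equiv-lH_{l}.
\]
The integral of $\sum_{\nu}\partial_{\nu}\big(Y^{\nu}\langle H_{j},H_{l}\rangle e^{\lambda}\big)$ vanishes; there is no boundary term because $Y=O(\delta)$ and $\langle H_{j},H_{l}\rangle e^{\lambda}$ is integrable. Since $Y\lambda=\lambda'$, this says
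\[
(H_{j+1},H_{l})_{\lambda}=(j+l+1-2\sigma)(H_{j},H_{l})_{\lambda}+\mathcal{E},
\]
where $\mathcal{E}$ stands for any quantity bounded by $C\e\|M\|_{\lambda}^{2}+C_{\e}$. Define $\Lambda\geq 0$ by $\|H_{m}\|^{2}_{\lambda}=\Lambda^{2}\,\Gamma(2m+1-2\sigma)$. The recursion and Hermitian symmetry give
\[
(H_{j},H_{l})_{\lambda}=\Lambda^{2}\,\Gamma(j+l+1-2\sigma)+\mathcal{E}=\Lambda^{2}\int_{0}^{\infty}x^{j+l-2\sigma}e^{-x}dx+\mathcal{E}.
\]
Combine this with \eqref{coercive} and absorb. For small $\e$, we obtain
\begin{equation}\label{gram}
\|M\|_{\lambda}\leq C\Lambda+C_{\e},\qquad\|H_{p}\|_{\lambda}^{2}=\Lambda^{2}+\mathcal{E},\qquad\|H_{\tilde p}\|_{\lambda}^{2}=\Lambda^{2}\|\tilde p\|_{*}^{2}+\mathcal{E}.
\end{equation}

It remains to compute $\db H_{j}$. Let $\beta=\sum\beta_{l}\,d\overline{z}_{l}$, where $\beta_{l}=\sum_{\nu}\varphi_{z_{\nu}\overline{z}_{l}}Y^{\nu}$, and let $Z_{l}=\partial Z/\partial\overline{z}_{l}$. Differentiating $Y=Z/Z\varphi$ gives
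\[
\frac{\partial Y}{\partial\overline{z}_{l}}=-\beta_{l}Y+T_{l},\qquad T_{l}=\frac{Z_{l}-(Z_{l}\varphi)Y}{Z\varphi}.
\]
Because $Z$ is smooth, $T_{l}=O(\delta)$. Also $T_{l}\varphi=0$, so that $T_{l}\rho=-t\,T_{l}h=O(\e\delta)$. Thus $T_{l}=\sum O(\delta)L_{\nu}+O(\e\delta)X$. By Step 3, the terms of $\db H_{j}$ that contain $T_{l}$ are $\equiv 0$. So is $Y^{(j)}\db H$, by \eqref{H}. Hence $\db H_{j}\equiv-j\beta\wedge H_{j}$, and
\begin{equation}\label{key}
\db H_{p}+\db\lambda\wedge H_{p}\equiv 2\sigma(\db\varphi-\beta)\wedge H_{p}-\beta\wedge H_{\tilde p}+(\lambda'-2\sigma)\,\db\varphi\wedge H_{p}.
\end{equation}
The form $\beta$ is dual to $Y$ with respect to the complex Hessian of $\varphi$. So $|\beta|^{2}_{[\varphi]}=1+O(\e)$ by \eqref{Y}, and the corresponding inner product of $\db\varphi$ with $\beta$ is $\overline{Y}\varphi=1$. Since $\varphi\in\cP(1/\eta)$,
\begin{equation}\label{pyth}
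|\db\varphi-\beta|^{2}_{[\varphi]}=|\db\varphi|^{2}_{[\varphi]}-2+|\beta|^{2}_{[\varphi]}\leq\frac{1-\eta}{\eta}+C\e.
\end{equation}

Now apply Proposition \ref{orth}(b) to \eqref{perpp}, with exponent $s_{0}$. We have $|\cdot|_{[\lambda]}\leq(2s_{0})^{-1/2}|\cdot|_{[\varphi]}\leq C|\cdot|$; here it matters that $c$ in Proposition \ref{weight} does not depend on $\e$. With \eqref{wedge}, \eqref{key}, and \eqref{pyth}, the result is
\[
\|H_{p}\|_{\lambda}\leq\sqrt{\frac{2\sigma(1-\eta)}{\eta}}\,\|H_{p}\|_{\lambda}+\frac{\|H_{\tilde p}\|_{\lambda}}{\sqrt{2\sigma}}+C\sqrt{\e}\,\|M\|_{\lambda}+C_{\e}.
\]
Inserting \eqref{gram} gives $\Lambda\leq(\Theta+C\sqrt{\e})\Lambda+C_{\e}$. By \eqref{theta}, we can fix $\e$ so that $\Theta+C\sqrt{\e}<1$. Then $\Lambda$, and with it $\|M\|_{\lambda}$, is bounded uniformly in $\tau$. This completes Step 4.

\smallskip

Finitely many of the intervals $(\sigma-\e,\sigma+\e)$ from Step 4 cover $[\sigma_{0},s]$. Take a partition of $[\sigma_{0},s]$, of mesh less than $\gamma$, such that consecutive points lie in one of these intervals. Choose it so that it omits $1/2$, and contains $1$ if $s>1$. Starting from Step 2 and applying Step 4 to consecutive points, we arrive at $H\in\cW^{s}$. Hence $u=H+F\in W^{s}$.
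\end{proof}

\section{Proof of Theorem \ref{sharp}}\label{examples}

\begin{proof}[Proof of Theorem \ref{sharp}]
It suffices to treat positive $s\notin I_{r}$ with $s<r$. For such $s$, changes of variables of class $C^{k,\alpha}$ preserve $W^{s}$. For $j\geq 1$, let $a_{j}=2^{-jr}$ if $\alpha<1$, and $a_{j}=j^{-2}2^{-jr}$ if $\alpha=1$. Lacunary series with frequencies $2^{j}$ and these coefficients are of class $C^{k,\alpha}$, and even $C^{k+1}$ if $\alpha=1$. In both cases,
\begin{equation}\label{diverge}
\sum a_{j}^{2}\,2^{j(2s+1)}=\infty.
\end{equation}

(a) For small $c>0$, the map $F(\zeta)=\zeta+c\sum a_{j}\zeta^{2^{j}}$ satisfies $|F'-1|<1/2$ on the unit disc $\mathbb{D}$. So it is a conformal map onto a domain $D$, and a $C^{k,\alpha}$ diffeomorphism of the closures. Let $G=F^{-1}$, and let $\chi$ be smooth and convex on $[0,\infty)$, vanishing exactly on $[0,1]$. The domain
\[
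\Omega=\{(z_{1},z')\in D\times\C^{n-1}:|G(z_{1})|^{2}+\chi(|z'|^{2})<1\}
\]
has $C^{k,\alpha}$ boundary, and the displayed defining function is plurisubharmonic. The map $(G(z_{1}),z')$ takes $\Omega$ onto a complete Reinhardt domain. Hence the Bergman kernel $K_{\Omega}(z,0)$ is a nonzero multiple of $G'(z_{1})$. It equals $P_{0}f$ for a radial $f\in C^{\infty}_{0}(\Omega)$ with integral one.

Suppose $P_{0}f\in W^{s}$. Since $\Omega\supset D\times\{|z'|<1\}$, we get $G'\in W^{s}(D)$, and so $1/F'=G'\circ F\in W^{s}(\mathbb{D})$. As $W^{s}\cap L^{\infty}$ is stable under composition with smooth functions, $F'\in W^{s}(\mathbb{D})$. But $\sum b_{\nu}\zeta^{\nu}\in W^{s}(\mathbb{D})$ only if $\sum|b_{\nu}|^{2}(1+\nu)^{2s-1}<\infty$. This contradicts \eqref{diverge}.

\smallskip

(b) The function $g(x)=\sum a_{j}\cos(2^{j}x)$ is $C^{2}$, since $r\geq 2$. By \eqref{diverge}, $g'$ is not in $W^{s-1/2}$ of the circle. Up to a trigonometric polynomial, $g'$ has arbitrarily small period, so it is not in $W^{s-1/2}$ of any interval. With $z_{j}=x_{j}+iy_{j}$ and small $c>0$, the domain
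\[
\Omega=\Big\{|z|^{2}+c\sum_{j<n}g(x_{j})<1\Big\}
\]
is strictly convex. We claim that every $(0,q)$--form $u\in W^{s}\cap\dom(\dbs)$, $q\geq 1$, has trace zero. The boundary condition reads
\[
\sum_{j\leq n}\overline{z}_{j}u_{jK}+\frac{c}{2}\sum_{j<n}g'(x_{j})u_{jK}=0.
\]
Near a point where $z_{n}\neq 0$, the boundary is the graph of $x_{n}$ or $y_{n}$ over the other real coordinates. Fix $j<n$. On almost every line parallel to the $x_{j}$--axis, the traces are locally in $W^{s-1/2}$, and the $g'(x_{l})$ with $l\neq j$ are constant. So $g'(x_{j})u_{jK}$ is locally in $W^{s-1/2}$ on such a line. As $s-1/2\geq 1$, the function $u_{jK}$ is continuous on the line, and where it does not vanish we could divide by it to get $g'\in W^{s-1/2}$ on an interval. Hence $u_{jK}=0$ on $b\Omega$ for $j<n$. The boundary condition then gives $u_{nK}=0$, and the claim is proved.

Now let $1\leq q\leq n-1$, $|J|=q$, and $j\notin J$. The form $u=(I-P_{q})(\overline{z}_{j}\,d\overline{z}_{J})$ lies in $\dom(\dbs)$, and $\db u=d\overline{z}_{j}\wedge d\overline{z}_{J}$. If $u$ were in $W^{s}$, its trace would vanish, and the coefficients of $\db u$ would have integral zero. So $u\notin W^{s}$.

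Finally, let $f=d\overline{z}_{J}=-\vartheta(z_{j}\,d\overline{z}_{j}\wedge d\overline{z}_{J})$. The form $N_{q}f$ is closed, because $f$ is. If it were in $W^{s}$, its trace would vanish, and integration by parts would give $(N_{q}f,f)=0$. This is impossible, as $N_{q}$ is positive and injective.
\end{proof}

\end{document}
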